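# The Freiheitssatz in every characteristic and Makar-Limanov's bounded rank problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an algebraically closed division algebra over every algebraically closed field, and deduce the Freiheitssatz for associative algebras over every field. Both results were previously known only in characteristic zero. We also prove that, over any field, a nonconstant noncommutative polynomial takes values of bounded rank on $n\times n$ matrices as $n\to\infty$. This answers a question of Makar-Limanov.

## 1. Introduction

Cimprič's Nullstellensatz for matrix polynomials [C1] and Bergman's for free algebras [HM] describe the consequences of equations $f(X)v=0$ imposed on a vector $v$. The ideal theory behind [C1] has since been settled for PI algebras and free algebras [C2, C3]. These results do not address the existence half of Hilbert's theorem for true zeros. Can a nonconstant noncommutative polynomial be made to vanish on *all* vectors of a nonzero module? The polynomial $t_1t_2-t_2t_1-1$ has no matrix zero in characteristic zero. Can $f(X)$ at least vanish on a subspace of bounded codimension?

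We answer both questions affirmatively over every field.

**Theorem A (Freiheitssatz).** *Let $k$ be any field, and let $f\in k\langle t_1,\dots,t_m\rangle$ involve $t_m$. Then*
$$(f)\cap k\langle t_1,\dots,t_{m-1}\rangle=0 .$$
*More precisely, $f$ has a zero $(a_1,\dots,a_m)$ in a division $k$-algebra such that $a_1,\dots,a_{m-1}$ freely generate a free algebra. In particular, every nonconstant polynomial generates a proper two-sided ideal.*

**Theorem B.** *For every algebraically closed field $K$ there is a division algebra $\mathbb D$ with centre $K$ such that every $g\in(\mathbb D*_KK[y])\setminus\mathbb D$ has a root in $\mathbb D$.*

Here $*_K$ is the free product, so $g$ is a sum of terms $a_0ya_1y\cdots ya_i$ with $a_j\in\mathbb D$.

**Theorem C.** *Let $k$ be any field and $f\in k\langle t_1,\dots,t_m\rangle\setminus k$. There is a constant $C$ such that for every $n$ some $X\in M_n(k)^m$ satisfies $\operatorname{rank}f(X)\le C$.*

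### Previous results

Makar-Limanov [ML] constructed an algebraically closed skew field of characteristic zero in 1985, and deduced the Freiheitssatz in that characteristic. See also Kolesnikov [K]. The positive characteristic case is recorded as open in [MU], [KMRY, §4.3] and [RV]. Even the properness of $(f)$ was unknown.

Makar-Limanov asked whether Theorem C holds, as a route to that problem (see [RV, §1]). Rowen and Vishne [RV] gave a partial answer by producing triangular values with all but boundedly many diagonal entries prescribed. The weaker asymptotic conjecture
$$\inf_n\ \tfrac1n\min_X\operatorname{rank}f(X)=0$$
is stated in [V, Conjecture 6.1] for algebraically closed fields of characteristic zero. It was recently proved by Yan, Shen and Yang [YSY].

Thus Theorems A and B are new in positive characteristic, and Theorem C is new in every characteristic.

### The method

As in [ML], we solve equations term by term in a ring of series, using Newton polygons. There are two further ingredients.

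First, the linear steps are difference equations with constant coefficients. Their solutions introduce nonconstant coefficients, which would obstruct later steps. We embed the ring in a larger one in which all *leading* coefficients are constant again.

Second, we force the multiplicity $\mu$ to drop by a Tschirnhaus transformation. For commuting variables this requires division by $\mu$. For noncommuting variables, the $\mu$ places where a term can be inserted into a word can be told apart, except at finitely many exponents. No division by $\mu$ is needed.

We use Neumann's lemma [N]. In an ordered abelian group, the sum of two well-ordered sets is well ordered, and each of its elements has finitely many representations. Moreover, a well-ordered set of positive elements generates a well-ordered semigroup.

## 2. Frames and expansions

In Sections 2–4, $K$ is an algebraically closed field.

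### 2.1. Series

Let $\Gamma\ne0$ be a totally ordered abelian group acting by $K$-automorphisms on a commutative polynomial ring $E$ over $K$. The group algebra $K\Gamma$, with basis $[\gamma]$, then acts on $E$. Form the skew group algebra
$$A=\bigoplus_{\gamma\in\Gamma}Ex^\gamma,\qquad x^\gamma e=(\gamma e)x^\gamma .$$
The algebra $A\langle y\rangle=A*_KK[y]$ has a basis of words
$$m_0x^{\gamma_0}\,y\,m_1x^{\gamma_1}\,y\cdots y\,m_ix^{\gamma_i},$$
where the $m_j$ are monomials of $E$. This word has *degree* $\sum\gamma_j\in\Gamma$ and *$y$-degree* $i$. An element is *pure* if it is a linear combination of words in which every $m_j$ is $1$.

Put $y_\gamma=x^\gamma yx^{-\gamma}$. For $L=\sum c_\gamma[\gamma]$ put $y_L=\sum c_\gamma y_\gamma$. The pure elements of degree zero form the free algebra on the $y_\gamma$, which we identify with the tensor algebra $T(K\Gamma)$. The substitution $y\mapsto ex^\rho$, with $e\in E$, sends $y_L$ to $(Le)x^\rho$.

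Let $\widehat A$ be the ring of formal sums $\sum e_\gamma x^\gamma$ with well-ordered support. Let $\mathcal P(A)$ be the ring of formal sums $g=\sum_\gamma g[\gamma]$ with well-ordered support and bounded $y$-degree, where $g[\gamma]\in A\langle y\rangle$ has degree $\gamma$. Write $g_i$ for the part of $y$-degree $i$. For $g\neq0$, let $v(g)$ be the least degree occurring in $g$, and call $\operatorname{in}(g)=g[v(g)]$ its *initial form*.

By Neumann's lemma, the substitutions $g\mapsto g(a+yx^\rho)$ and the evaluations $g\mapsto g(a)$ are well-defined homomorphisms for all $a\in\widehat A$ and $\rho\in\Gamma$.

### 2.2. The axioms

We call $A$ a **frame** if it is equipped with a function $\operatorname{ord}:K\Gamma\setminus\{0\}\to\mathbb Z_{\ge0}$ such that $\operatorname{ord}([\gamma]L)=\operatorname{ord}L$ and the following hold for every $L\ne0$.

* **(F1)** $LE=E$.
* **(F2)** There is $\eta\in E$ with $L\eta=1$ such that $L'\eta\in K$ whenever $\operatorname{ord}L'\ge\operatorname{ord}L$, and $L'\eta=0$ whenever $\operatorname{ord}L'>\operatorname{ord}L$.

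Let $D$ be a positive integer. An **expansion of level $D$** is a $K$-algebra homomorphism $\varphi:A\to A'$ to another frame, with the following properties. The group of $A'$ is $\Gamma'=\Gamma\oplus\Delta$ with $\Delta\ne0$, ordered lexicographically with $\Gamma$ dominant. Extending $\varphi$ by $\varphi(y)=y$, we require:

* **(E1)** $\varphi(x^\gamma)=x^{D\gamma}$ and $\varphi(E)\subseteq\bigoplus_{\delta\in D\Delta}E'x^\delta$. The map $[\gamma]\mapsto[D\gamma]$, also denoted $\varphi$, multiplies $\operatorname{ord}$ by a positive constant.
* **(E2)** If $0\ne h\in A\langle y\rangle$ is homogeneous for $\Gamma$, then $\varphi(h)\ne0$ and $\operatorname{in}\varphi(h)$ is pure.
* **(E3)** For each monomial $m\ne1$ of $E$, the coefficient of $1$ in $\varphi(m)$, with respect to the basis $m'x^{\gamma'}$ of $A'$, is zero.

An expansion sends an element of degree $\gamma$ to a finite sum with degrees in $D\gamma+D\Delta$. It therefore extends termwise to embeddings $\widehat A\to\widehat{A'}$ and $\mathcal P(A)\to\mathcal P(A')$, compatible with substitution. For $0\ne g\in\mathcal P(A)$,
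$$\operatorname{in}\varphi(g)\text{ is pure},\qquad v(\varphi g)\in Dv(g)+D\Delta .\tag{1}$$

### 2.3. Binomial frames

Let $I$ be a nonempty set. Let $\Gamma$ be free abelian on $\varepsilon_i$ $(i\in I)$, with any group order. Put
$$E=K[\theta_{i,j}:i\in I,\ j\ge1],\qquad \theta_{i,0}=1 .$$
Let $\varepsilon_i$ act by $\theta_{i,j}\mapsto\theta_{i,j}+\theta_{i,j-1}$ for $j\ge1$, fixing the variables with a different first index. Give $\theta_{i,j}$ weight $j$. The weight of a polynomial is the largest weight of its monomials. Each operator $[\gamma]-1$ lowers weight.

Put $z_i=[\varepsilon_i]-1$, and let $\operatorname{ord}L$ be the order of $L$ as a power series in the $z_i$. We call the resulting $A$ a *binomial frame*.

Let $M\subset E$ be the span of the monomials $\theta^{[\alpha]}=\prod_i\theta_{i,\alpha_i}$, where $\alpha$ runs over the finitely supported multi-indices. Then
$$z^\beta\theta^{[\alpha]}=\theta^{[\alpha-\beta]},\tag{2}$$
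where the right side is zero unless $\beta\le\alpha$ coordinatewise.

**Lemma 1.** *Let $I$ be finite and $H$ a subgroup of $\Gamma$. If $L\in K\Gamma$ is not a zero divisor in $K[[z]]/([h]-1:h\in H)$, then $L$ is surjective on the invariants $M^H$ and on $E^H$. This holds over any ground field.*

*Proof.* By (2), the full linear dual of $M$ is $K[[z]]$, and the transpose of $L$ is multiplication by $L$. The subspace $M^H$ is the common kernel of finitely many operators $[h]-1$. Its dual is therefore the stated quotient ring. As $L$ is injective on this dual, it is surjective on $M^H$.

We show that $eM^H\subseteq LE^H$ for all $e\in E^H$, by induction on the weight of $e$. Given $m\in M^H$, choose $m'\in M^H$ with $Lm'=m$. If $L=\sum c_\gamma[\gamma]$, then
$$L(em')-em=\sum_\gamma c_\gamma(\gamma e-e)(\gamma m').$$
Each $\gamma e-e$ lies in $E^H$ and is zero or of smaller weight. So the right side lies in $LE^H$, completing the induction. Finally, $1\in M^H$. ∎

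**Lemma 2.** *A binomial frame is a frame. For every $D\geq1$ it has an expansion of level $D$ into a binomial frame.*

*Proof.* For (F1), apply Lemma 1 with $H=0$ to finite subsets of $I$. For (F2), choose a term $cz^\alpha$ of least total degree in $L$, and take $\eta=c^{-1}\theta^{[\alpha]}$. The required properties follow from (2).

To construct the expansion, put $I'=I\sqcup(I\times\mathbb Z_{\ge1})$. Then $\Delta$ is free on the elements $\varepsilon_{(i,j)}$. Order $\Delta$ first by the homomorphism $w(\varepsilon_{(i,j)})=j$, breaking ties by any group order. Put
$$u_{i,j}=x^{-D\varepsilon_{(i,j)}}\quad(j\ge1),\qquad u_{i,0}=1 .$$
These elements commute with each other and with the subalgebra $A\subset A'$.

The operator $[D\varepsilon_i]-1$ kills $1$, and by Lemma 1 it is surjective on the span of $1,\theta_{i,1},\theta_{i,2},\dots$. Starting with $\vartheta_{i,0}=1$, we can therefore choose $\vartheta_{i,j}$ in the span of $\theta_{i,1},\theta_{i,2},\dots$ such that
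$$([D\varepsilon_i]-1)\vartheta_{i,j}=\vartheta_{i,j-1}\qquad(j\ge1).$$
Define
$$\varphi(x^\gamma)=x^{D\gamma},\qquad \varphi(\theta_{i,j})=\sum_{l=0}^j\vartheta_{i,j-l}\,u_{i,l}.$$
The elements $\varphi(\theta_{i,j})$ commute. Conjugation by $x^{D\varepsilon_i}$ sends $\varphi(\theta_{i,j})$ to $\varphi(\theta_{i,j})+\varphi(\theta_{i,j-1})$ and fixes those with a different first index. Hence $\varphi$ is a homomorphism.

Write $(1+z)^D-1=cz^s+\cdots$ with $c\ne0$. Then $\varphi$ multiplies $\operatorname{ord}$ by $s$, and (E1) holds. For $j\ge1$, the element $\varphi(\theta_{i,j})$ is a polynomial without constant term in commuting variables $\theta$ and $u$. This gives (E3).

For (E2), let $r$ be the largest total weight of a basis word occurring in $h$. Every term of $\varphi(h)$ has $\Delta$-degree $\delta$ with $w(\delta)\ge-Dr$. The terms with equality come from the words of weight $r$, by the replacements $\theta_{i,j}\mapsto u_{i,j}$ and $x^\gamma\mapsto x^{D\gamma}$. Distinct words give distinct pure words. So this part of $\varphi(h)$ is nonzero and pure, and it contains the initial form. ∎

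### 2.4. Weyl frames

This second family is needed only for Theorem C in characteristic zero. Suppose that $K$ has infinite transcendence degree over a subfield $k$ of characteristic zero.

Let $\Gamma=\mathbb Z^r$, with any group order. Let $\pi:\Gamma\to K$ be additive and send the standard basis to elements algebraically independent over $k$. Put $E=K[\theta]$ and $\gamma\theta=\theta+\pi(\gamma)$. Then $L=\sum c_\gamma[\gamma]$ acts as
$$\sum_\gamma c_\gamma\exp(\pi(\gamma)\partial),\qquad\partial=d/d\theta .\tag{3}$$
Since $\pi$ is injective, this power series in $\partial$ is nonzero when $L\ne0$. Let $\operatorname{ord}L$ be its order. We call the resulting $A$ a *Weyl frame*.

**Lemma 3.** *A Weyl frame is a frame. For every $D\ge1$ it has an expansion of level $D$ into a Weyl frame.*

*Proof.* The operator (3) is $\partial^{\operatorname{ord}L}$ times an invertible power series. This gives (F1), and (F2) holds with $\eta$ a multiple of $\theta^{\operatorname{ord}L}$.

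Take $\Delta=\mathbb Z\varepsilon$ with $\varepsilon>0$. Let $\pi'=\pi/D$ on $\Gamma$, and let $\pi'(\varepsilon)$ be a new transcendental. Put $u=x^{-D\varepsilon}$ and define
$$\varphi(x^\gamma)=x^{D\gamma},\qquad\varphi(\theta)=\theta+u .$$
This respects the defining relations and preserves $\operatorname{ord}$. We have $(\theta+u)^j=\sum_{l=0}^je_l(\theta)u^l$ with $e_0=\theta^j$ and $e_j=1$. This gives (E1) and (E3).

The initial form of $\varphi(h)$ comes from the words of $h$ of largest total degree in $\theta$, by the replacements $\theta\mapsto u$ and $x^\gamma\mapsto x^{D\gamma}$. Distinct words give distinct pure words, so (E2) holds. ∎

## 3. Reducing the multiplicity

Let $A$ be any frame. For $\mu\ge1$, call $g\in\mathcal P(A)$ **$\mu$-regular** if $v(g)=0$ and its initial form is pure and homogeneous of $y$-degree $\mu$:
$$P=\operatorname{in}(g)=\sum_\beta c_\beta\,y_{\beta_1}\cdots y_{\beta_\mu}.$$
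Define a finite set of exceptional exponents by
$$S(P)=\{\beta'_{\mu-1}-\beta_\mu:\ c_\beta\ne0,\ c_{\beta'}\ne0\}$$
for $\mu\ge2$, and put $S(P)=\varnothing$ for $\mu=1$. The **complexity** of $g$ is the pair
$$\bigl(\mu,\ |S(P)\cap\Gamma_{>0}|\bigr).$$
Complexities are ordered lexicographically, so they are well ordered. Expansions preserve regularity and complexity.

### 3.1. The Tschirnhaus transformation

Fix a $\mu$-regular $g$ and put $S=S(P)$. Group the terms of $P$ by their first $\mu-1$ letters:
$$P=\sum_\alpha y_{\alpha_1}\cdots y_{\alpha_{\mu-1}}\,y_{L_\alpha}.$$
Choose $\alpha$ so that $L=L_\alpha$ has least order among the nonzero $L_\alpha$. Put $\omega=y_{\alpha_1}\cdots y_{\alpha_{\mu-1}}$, with $\omega=1$ if $\mu=1$.

The part of $A\langle y\rangle$ of $y$-degree $\mu-1$ is a free right $A$-module with basis
$$m_1y_{\beta_1}m_2y_{\beta_2}\cdots m_{\mu-1}y_{\beta_{\mu-1}},\tag{4}$$
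where the $m_j$ are monomials of $E$. Let $\Phi(h)\in A$ be the right coefficient of $\omega$ in $h_{\mu-1}$. The map $\Phi$ preserves degrees, so it extends to $\mathcal P(A)\to\widehat A$.

**Lemma 4.**

(a) *For $e\in E$ and $\gamma\in\Gamma$,*
$$\Phi\bigl(P(ex^\gamma+y)\bigr)=(Le+c)x^\gamma$$
*for some $c\in K$. If $\gamma\notin S$, then $c=0$.*

(b) *Let $\varphi$ be an expansion, and let $\Phi'$ extract the coefficient of $\varphi(\omega)$. Then $\Phi'\varphi=\varphi\Phi$.*

*Proof.* (a) Inserting $ex^\gamma$ in position $j$ of $y_{\beta_1}\cdots y_{\beta_\mu}$ gives
$$y_{\beta_1}\cdots y_{\beta_{j-1}}(\beta_je)\,y_{\beta_{j+1}+\gamma}\cdots y_{\beta_\mu+\gamma}\,x^\gamma .$$
The terms with $j=\mu$ contribute $(Le)x^\gamma$. A term with $j<\mu$ contributes a scalar multiple of $x^\gamma$. This multiple is zero unless $\beta_\mu+\gamma=\alpha_{\mu-1}$, which implies $\gamma\in S$.

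(b) By right linearity it suffices to check the elements (4). The image of such an element is a sum of products
$$e_1x^{\delta_1}y_{D\beta_1}\,e_2x^{\delta_2}y_{D\beta_2}\cdots,$$
where $e_jx^{\delta_j}$ is a homogeneous component of $\varphi(m_j)$ and $\delta_j\in\Delta$. Moving the powers of $x$ to the right changes the $j$th index to $D\beta_j+\delta_1+\dots+\delta_j$. A contribution to the coefficient of $\varphi(\omega)$ thus requires $\beta=\alpha$ and all $\delta_j=0$. It is then the product of the constant terms of the $e_j$. By (E3), this is $1$ if all $m_j=1$, and is $0$ otherwise. ∎

**Lemma 5.** *Let $\Sigma$ be the semigroup generated by the positive degrees occurring in $g$. There is $a=\sum_{\gamma\in\Sigma}e_\gamma x^\gamma\in\widehat A$ such that*
$$\Phi\bigl(g(a+y)\bigr)\in\sum_{\gamma\in S}Kx^\gamma .$$
*In particular, $g(a)=0$ if $\mu=1$.*

*Proof.* The set $\Sigma$ is well ordered. For any $a$ supported in $\Sigma$, the series $\Phi(g(a+y))$ is also supported in $\Sigma$, because $\Phi(P)=0$. Its component of degree $\gamma$ is
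$$\Phi\bigl(P(e_\gamma x^\gamma+y)\bigr)+r_\gamma x^\gamma,$$
where $r_\gamma\in E$ depends only on $g$ and the $e_{\gamma'}$ with $\gamma'<\gamma$. Indeed, a term of total degree $\gamma$ containing $e_\gamma x^\gamma$ can contain no other factor of positive degree.

Using (F1), choose the $e_\gamma$ by transfinite recursion so that
$$Le_\gamma=-r_\gamma .\tag{5}$$
Lemma 4(a) gives the result. ∎

### 3.2. The reduction step

**Proposition 6.** *Let $g$ be $\mu$-regular and let $a$ be as in Lemma 5. Suppose $g(a)\ne0$, and let $\bar a$ be the sum of the terms of $a$ of degree at most $v(g(a))$. Let*
$$A\xrightarrow{\ \varphi_1\ }A'\xrightarrow{\ \varphi_2\ }A''$$
*be expansions, the first of level divisible by $\mu!$, and put $\psi=\varphi_2\varphi_1$. Then there are a finite sum $b\in A''$ and $\sigma,\kappa\in\Gamma''$ such that*
$$\psi(g)\bigl(\psi(\bar a)+b+yx^\sigma\bigr)\,x^\kappa$$
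*is regular and has smaller complexity than $g$.*

*Proof.* By Lemma 5 we have $\mu\ge2$.

**Step 1: making the initial forms pure.** The series $g(\bar a+y)$ has initial form $P$. It agrees with $g(a+y)$ in all degrees at most $v(g(a))$. Put
$$G=\varphi_1\bigl(g(\bar a+y)\bigr).$$
From now on, $P,S,L_\alpha,L,\Phi$ denote the corresponding objects over $A'$. By (E1), $L$ still has least order among the $L_\alpha$.

The series $G$ is $\mu$-regular with initial form $P$, and $G_0\ne0$. By (1), each nonzero $G_i$ has a pure initial form whose degree is divisible by $\mu!$. Lemmas 4(b) and 5, with the lexicographic order on $\Gamma'$, give
$$\Phi(G)[\gamma]=0\qquad\text{whenever }\gamma\le v(G_0)\text{ and }\gamma\notin S.\tag{6}$$

**Step 2: the Newton polygon.** Put
$$\rho=\max_{1\le i\le\mu,\ G_i\ne0}\frac{v(G_0)-v(G_i)}{i}\in\Gamma',\qquad h(y)=G(yx^\rho)\,x^{-v(G_0)} .$$
Since $v(G_\mu)=0$, we have $\mu\rho\ge v(G_0)>0$. For $G_i\neq0$,
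$$v(h_i)=v(G_i)+i\rho-v(G_0).$$
This is nonnegative for $i\le\mu$ and positive for $i>\mu$. It vanishes for $i=0$ and for some $i\ge1$. Hence $Q=\operatorname{in}(h)$ is a nonconstant element of $T(K\Gamma')$, of $y$-degree at most $\mu$, with $Q_0\ne0$.

If $Q_\mu\ne0$, then $v(G_0)=\mu\rho$ and
$$Q_\mu=P^\rho:=P(yx^\rho)x^{-\mu\rho}=\sum_\beta c_\beta\,y_{\beta_1}y_{\beta_2+\rho}\cdots y_{\beta_\mu+(\mu-1)\rho}.\tag{7}$$

**Step 3: choosing a direction.** Let $V\subset K\Gamma'$ be the smallest subspace with $Q\in T(V)$. It is nonzero and finite-dimensional. Choose $0\ne N_1\in V$ of least order, subject to the following rule. If $Q_\mu\ne0$, then (7) shows that $V$ contains every $[(\mu-1)\rho]L_\alpha$. In that case we take $N_1=[(\mu-1)\rho]L$ whenever this element has least order in $V$.

Choose $\eta$ for $N_1$ by (F2). Then $V\eta\subseteq K$ and $N_1\eta=1$. Extend $N_1$ to a basis $N_1,\dots,N_r$ of $V$ with $N_j\eta=0$ for $j\ge2$. Put $Y_j=y_{N_j}$ and write
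$$Q=q(Y_1,\dots,Y_r),$$
where $q$ is a noncommutative polynomial over $K$. By minimality of $V$, it involves $Y_1$. For $s\in K$, the substitution $y\mapsto s\eta+y$ replaces $Y_1$ by $s+Y_1$ and fixes the other $Y_j$.

Write $\Gamma''=\Gamma'\oplus\Delta'$ and fix $0<\varepsilon\in\Delta'$.

**Case 1: $q(s,0,\dots,0)$ is a nonconstant polynomial in $s$.** Let $s\in K$ be a root. It is nonzero because $Q_0\ne0$. The series $h'=h(s\eta+y)$ has initial form
$$Q'=q(s+Y_1,Y_2,\dots,Y_r).$$
This is pure and has no constant term. Let $\nu$ be the least $y$-degree occurring in it, so $1\le\nu\le\mu$.

Suppose $\nu<\mu$. Then $\varphi_2(h')(yx^\varepsilon)x^{-\nu\varepsilon}$ is $\nu$-regular. Indeed, $Q'_i$ contributes in degree $(i-\nu)\varepsilon$, and the degrees of all other terms have positive $\Gamma'$-component.

Suppose $\nu=\mu$. Then $Q'=Q_\mu=P^\rho$, so $h'$ is $\mu$-regular. By (7), $S(P^\rho)=S-\rho$. We claim that $\rho\in S$. As $\rho>0$, this will show that $h'$, and hence $\varphi_2(h')$, has smaller complexity than $g$.

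We have $Q=P^\rho(y-s\eta)$. Since $Q_0\ne0$, it follows that $P^\rho(\eta)\ne0$. Thus some $[(\mu-1)\rho]L_\alpha$ does not kill $\eta$. By (F2),
$$\operatorname{ord}L\le\operatorname{ord}L_\alpha\le\operatorname{ord}N_1 .$$
Our rule therefore gave $N_1=[(\mu-1)\rho]L$, and so $L\eta=1$.

Undoing the scaling in $Q=P^\rho(y-s\eta)$ and taking the part of $y$-degree $\mu-1$ gives
$$G_{\mu-1}[\rho]=\bigl(P(y-s\eta x^\rho)\bigr)_{\mu-1}.$$
If $\rho\notin S$, Lemma 4(a) yields $\Phi(G)[\rho]=-sx^\rho\ne0$. This contradicts (6), because $\rho\le\mu\rho=v(G_0)$. The claim follows.

**Case 2: $q(s,0,\dots,0)$ is constant.** Let $J\ge1$ be the largest number of occurrences of $Y_1$ in a word of $q$. Among the words with $J$ occurrences, let $\nu$ be the least number of other letters. No positive power of $Y_1$ is a word of $q$, so
$$1\le\nu\le\mu-J<\mu .$$
Put $u=x^{-\varepsilon}$ and $Z_j=\varphi_2(Y_j)$, and consider
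$$h''=\varphi_2(h)\bigl(u^\mu\varphi_2(\eta)+yu^{-1}\bigr).$$
Apart from terms whose degrees have positive $\Gamma'$-component, this equals
$$q\bigl(u^\mu+Z_1u^{-1},\ Z_2u^{-1},\dots,Z_ru^{-1}\bigr).$$

Expand this expression. A term of $y$-degree $i$ in which $u^\mu$ is chosen $j$ times has degree $(i-\mu j)\varepsilon$. Since $\nu<\mu$, the least such degree is $(\nu-\mu J)\varepsilon$. It arises exactly from the words with $J$ letters $Y_1$ and $\nu$ other letters, by choosing $u^\mu$ at every $Y_1$.

Distinct words of this kind give distinct expressions $u^{n_0}Z_{j_1}u^{n_1}\cdots Z_{j_\nu}u^{n_\nu}$. These expressions are linearly independent, because the elements $[n\varepsilon]\varphi_2(N_j)$, for $n\in\mathbb Z$ and $1\le j\le r$, are linearly independent in $K\Gamma''$. There is therefore no cancellation, and $h''x^{(\mu J-\nu)\varepsilon}$ is $\nu$-regular.

In each case the series obtained has the form stated in the proposition. ∎

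## 4. Proofs of Theorems B and A

**Proof of Theorem B.** Let $A_0$ be the binomial frame with one index and $\Gamma=\mathbb Z$. By Lemma 2, choose expansions $A_n\to A_{n+1}$ of level $(n+1)!$. Put
$$\mathbb D=\varinjlim\widehat{A_n}.$$
The transition maps are injective, so $\mathbb D\ne0$.

For any frame $A$, the natural map $\widehat A*_KK[y]\to\mathcal P(A)$ is injective. To see this, note that a finite-dimensional subspace of $\widehat A$ has a basis $b_j$ with linearly independent initial forms: take a basis adapted to the filtration by $v$. The products $b_{j_0}yb_{j_1}\cdots yb_{j_i}$ then have linearly independent initial forms, so they are linearly independent.

Let $g\in\mathbb D*_KK[y]$ have $y$-degree $d\ge1$. Regard it as an element of $\mathcal P(A_n)$ with $n\ge d$. After one more expansion, $\operatorname{in}(g_d)$ is pure. Choose $\rho$ so negative that
$$v(g_d)+d\rho<v(g_i)+i\rho$$
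for all $i<d$ with $g_i\ne0$. Then $g(yx^\rho)x^{-v(g_d)-d\rho}$ is $d$-regular.

Now apply Lemma 5 and Proposition 6 repeatedly. All subsequent levels are divisible by $d!$. Each application either gives a root or lowers the complexity, so we reach a root after finitely many steps. A root of a transformed equation gives a root of the preceding one. Hence $g$ has a root in $\mathbb D$.

Solving $ay=1$ for $a\ne0$ shows that $\mathbb D$ is a division ring. If $a\notin K$, then $ay-ya-1$ is nonconstant in the free product. It has a root, so $a$ is not central. ∎

**Proof of Theorem A.** Let $K=\bar k$. In $A_0$, write $\theta_j$ for the variables, $x=x^1$, and $\sigma$ for conjugation by $x$. For $d\ge\deg f$ put
$$a_l=\theta_{ld}\,x\qquad(1\le l<m).$$
The linear forms $\sigma^j\theta_{ld}$, with $0\le j<d$ and $1\le l<m$, form a basis of the span of $\theta_1,\dots,\theta_{(m-1)d}$. They are therefore algebraically independent. Since
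$$a_{l_1}\cdots a_{l_s}=\theta_{l_1d}\,\sigma(\theta_{l_2d})\cdots\sigma^{s-1}(\theta_{l_sd})\,x^s,$$
the words of length at most $d$ in the $a_l$ are linearly independent over $K$.

It follows that $f(a_1,\dots,a_{m-1},y)$ has positive $y$-degree. By Theorem B it has a root in $\mathbb D$. We obtain a homomorphism $k\langle t_1,\dots,t_m\rangle\to\mathbb D$ that kills $f$, but kills no nonzero polynomial of degree at most $d$ in $t_1,\dots,t_{m-1}$.

Take the ultraproduct of these homomorphisms along a nonprincipal ultrafilter on the integers $d$. Its target is a division algebra. It kills $f$ and is injective on $k\langle t_1,\dots,t_{m-1}\rangle$. ∎

## 5. Proof of Theorem C

Let $\mathcal B(k)$ consist of the $\mathbb Z\times\mathbb Z$ matrices $X$ over $k$ for which there is $c\geq 0$ with $X_{ij}=0$ whenever $i<j-c$. Entries of products are finite sums, so $\mathcal B(k)$ is an algebra.

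**Lemma 7.** *If $f$ has a zero in $\mathcal B(k')$ for a finite extension $k'/k$, then Theorem C holds for $f$.*

*Proof.* Replacing entries by their matrices in the regular representation of $k'$, we may assume $k'=k$. Let $f(X_1,\dots,X_m)=0$, let $c$ work for every $X_l$, and put $d=\deg f$.

The $(i,j)$ entry of a product of at most $d$ of the $X_l$ involves only indices between $j-dc$ and $i+dc$. Let $X^{(n)}$ be the tuple of submatrices indexed by $1,\dots,n$. Then $f(X^{(n)})_{ij}=f(X)_{ij}=0$ whenever $j>dc$ and $i\le n-dc$. So $f(X^{(n)})$ is supported on at most $dc$ columns and $dc$ rows. Its rank is at most $2dc$. ∎

To find such a zero, we repeat the construction of Section 4, using only finite sums until the last step.

### 5.1. A finite version of the construction

In positive characteristic, take $K=\bar k$ and use binomial frames. In characteristic zero, take an algebraically closed $K$ of infinite transcendence degree over $k$ and use Weyl frames.

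A *stage* consists of such a frame with $\Gamma$ of finite rank, finite sums $X_1(y),\dots,X_m(y)\in A\langle y\rangle$, and $\kappa\in\Gamma$, such that
$$g=f\bigl(X_1(y),\dots,X_m(y)\bigr)x^\kappa$$
is regular. For the first stage take $\Gamma=\mathbb Z$, $X_l(y)=y_lx^{-1}$ and $\kappa=d=\deg f$. The $y_l$ are free generators and $y\mapsto yx^{-1}$ is an automorphism, so $g$ is $d$-regular.

At any stage, let $F\subset\Gamma_{>0}$ be the finite set consisting of the positive degrees of $g$ and the absolute values of the nonzero elements of $S$. The convex hull of $F$ does not contain $0$, since otherwise a nonempty sum of positive elements would vanish. Hence
$$\mathcal C=\{\tau\in\operatorname{Hom}(\Gamma,\mathbb R):\tau>0\text{ on }F\}$$
is a nonempty open cone. Choose a surjection $\tau:\Gamma\to\mathbb Z$ in $\mathcal C$ that is injective on the support of $L$.

Reorder $\Gamma$ first by $\tau$, breaking ties by the old order. This changes neither the initial form nor the complexity of $g$. The semigroup $\Sigma$ of Lemma 5 now has only finitely many elements below any given element of $\Gamma$.

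Construct $a$ by Lemma 5, making the choices specified in §5.2 or §5.3 below. If $g(a)\ne0$, then $\bar a$ is a finite sum, and Proposition 6 gives a stage of smaller complexity. In the binomial case we retain only the finitely many indices that occur in the new data.

We eventually reach a stage with $g(a)=0$, that is,
$$f\bigl(X_1(a),\dots,X_m(a)\bigr)=0 .\tag{8}$$
Each $X_l(a)$ is supported in finitely many translates of $\Sigma\cup\{0\}$. Consequently:

$(*)$ For every $\tau'\in\mathcal C$ and every real $B$, only finitely many degrees $\gamma$ of $X_l(a)$ satisfy $\tau'(\gamma)\le B$.

It remains to specify the solutions of (5) and to represent (8) by matrices.

### 5.2. Characteristic $p>0$

At each stage, let $k'$ be a finite extension of $k$ containing the scalar coefficients of the $X_l(y)$. Let $N$ be a power of $p$ larger than every $j$ for which some $\theta_{i,j}$ occurs in them. Since $[N\varepsilon_i]-1=z_i^N$, the group $N\Gamma$ fixes all $\theta_{i,j}$ with $j<N$. Put
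$$H=N\ker\tau,\qquad E_0=k'[\theta_{i,j}:i\in I,\ j\ge1]^H .$$
The ring $E_0$ is $\Gamma$-stable, and the $X_l(y)$ and $g$ have coefficients in $\bigoplus_\gamma E_0x^\gamma$.

We claim that $LE_0=E_0$. Choose a basis $\gamma_1,\dots,\gamma_r$ of $\Gamma$ with $\tau(\gamma_1)=1$ and $\gamma_2,\dots,\gamma_r\in\ker\tau$. Put $\zeta_i=[\gamma_i]-1$. The ring $k'[[z]]$ is the completion of $k'\Gamma$ at its augmentation ideal, so the quotient in Lemma 1 is
$$k'[[\zeta_1,\dots,\zeta_r]]/(\zeta_2^N,\dots,\zeta_r^N).$$
This ring is free over $k'[[\zeta_1]]$. In it, $L=\sum c_\gamma[\gamma]$ differs by a nilpotent element from $\sum c_\gamma(1+\zeta_1)^{\tau(\gamma)}$. The latter is nonzero because $\tau$ is injective on the support of $L$. So $L$ is not a zero divisor, and Lemma 1 proves the claim.

If the earlier coefficients of $a$ lie in $E_0$, so does the remainder $r_\gamma$ in (5). We therefore choose every $e_\gamma$ in $E_0$.

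At the last stage, put $\Omega=\Gamma/H$. The fibres of $\tau:\Omega\to\mathbb Z$ all have size $N^{r-1}$. Enumerate $\Omega$ by $\mathbb Z$ so that $\tau$ is nondecreasing. Let $\operatorname{ev}:E_0\to k'$ take the constant term. On basis vectors $b_\lambda$, $\lambda\in\Omega$, define
$$x^\gamma b_\lambda=b_{\lambda+\gamma},\qquad e\,b_\lambda=\operatorname{ev}\bigl([-\lambda]e\bigr)\,b_\lambda .$$
This is well defined because $H$ fixes $E_0$, and it respects $x^\gamma e=(\gamma e)x^\gamma$.

The representation extends multiplicatively to series whose supports satisfy $(*)$, with values in $\mathcal B(k')$. Thus (8) gives a zero of $f$ in $\mathcal B(k')$.

### 5.3. Characteristic zero

At each stage, let $R\subset K$ be a finitely generated $k$-algebra containing $\pi(\Gamma)$, the scalar coefficients of the $X_l(y)$, and the inverse of the first nonzero coefficient of the series (3) for $L$. Since $\mathbb Q\subset R$, the operator $L$ is surjective on $R[\theta]$. We therefore choose every $e_\gamma$ in $R[\theta]$.

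Consider the last stage. The values of $\pi$ on the standard basis of $\Gamma=\mathbb Z^r$ are algebraically independent over $k$. They define a dominant morphism $\operatorname{Spec}R\to\mathbb A_k^r$, whose image contains a nonempty open set by Chevalley's theorem. The integer points of the open cone $\mathcal C$ are Zariski dense.

Hence there is a $k$-homomorphism $R\to\bar k$ that carries $\pi$ to an integer-valued $\tau'\in\mathcal C$. Its image is a finite extension $k'$ of $k$. Specialize the coefficients along this homomorphism. On basis vectors $b_j$, $j\in\mathbb Z$, define
$$x^\gamma b_j=b_{j+\tau'(\gamma)},\qquad\theta b_j=-j\,b_j .$$
Then $x^\gamma\theta x^{-\gamma}=\theta+\tau'(\gamma)$, as required. By $(*)$, equation (8) again gives a zero of $f$ in $\mathcal B(k')$.

In both characteristics, Lemma 7 completes the proof of Theorem C. ∎

**Remark.** The proof gives no bound for $C$ in terms of $\deg f$, and does not decide Volčič's question whether rank at most one can be attained [V, §6]. Theorem B constructs one algebraically closed division algebra over each $K$. It does not assert that every division algebra embeds in one.
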